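\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\numberwithin{equation}{section}

\begin{document}
\title[Multi-parameter multilinear ergodic averages]{Pointwise convergence of multilinear polynomial ergodic averages over unrestricted rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a multilinear polynomial Dunford--Zygmund theorem for commuting $\Z^r$-actions: if the iterates are polynomials in separate variables, with distinct degrees in each variable, then the averages over rectangles converge almost everywhere as the sides tend to infinity independently. This extends the theorem of Kosz, Mirek, Peluse, Wan, and Wright \cite{KMPWW} to any number of parameters.
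\end{abstract}

\maketitle

\section{Introduction}
The ergodic theorem of Dunford \cite{Dun} and Zygmund \cite{Zyg} deals with the averages
\begin{equation}\label{dz}
\frac1{N_1\cdots N_r}\sum_{n_1=1}^{N_1}\cdots\sum_{n_r=1}^{N_r} f(T_1^{n_1}\cdots T_r^{n_r}x),
\end{equation}
where $T_1,\dots,T_r$ preserve a measure. It asserts that for $f\in L^p$, $1<p<\infty$, they converge almost everywhere as $\min_jN_j\to\infty$, with no restriction on the relative sizes of the $N_j$.

Polynomial iterates were first treated by Bourgain \cite{B1}, in one parameter. If each $n_j$ in \eqref{dz} is replaced by a polynomial in $n_j$, the average is still a composition of one-parameter operators; see Mirek, Szarek, and Wright \cite{MSzW}. General polynomials in several variables were handled by Bourgain, Mirek, Stein, and Wright \cite{BMSW} for one transformation, and by Hejna-{\L}y\.zwa, Kim, Langowski, Mirek, Song, and Wright \cite{HKLMSW} for commuting transformations. All these results concern a single function.

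For several functions, the theory has been developed in one parameter. After Bourgain's double recurrence theorem \cite{B2}, Krause, Mirek, and Tao \cite{KMT} proved almost everywhere convergence of the Furstenberg--Weiss averages $\frac1N\sum_{n\le N}f(T^nx)g(T^{n^2}x)$. Kosz, Mirek, Peluse, Wan, and Wright \cite{KMPWW} then did the same for
\begin{equation}\label{onepar}
\frac1N\sum_{n=1}^N f_1(T_1^{P_1(n)}x)\cdots f_k(T_k^{P_k(n)}x)
\end{equation}
with commuting $T_i$ and integer polynomials of distinct degrees, answering that case of a question of Bergelson \cite{Ber}. Some multilinear averages in several variables are known to converge when all side lengths are functions of one parameter; see Chu and Frantzikinakis \cite{CF}.

The question whether multilinear polynomial averages converge almost everywhere over unrestricted rectangles is posed in \cite{BMSW}, as the multi-parameter form of the Furstenberg--Bergelson--Leibman conjecture. Norm convergence is known from Walsh \cite{Wal} and Zorin-Kranich \cite{ZK}. In this paper we settle the question for the Dunford--Zygmund analogue of \eqref{onepar}.

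Let $k\ge2$ and $r\ge1$. For $1\le i\le k$ and $1\le j\le r$, let $T_{i,j}$ be commuting invertible measure-preserving transformations of a $\sigma$-finite space $(X,\mu)$, and let $P_{i,j}\in\Z[n]$ be nonconstant. For $N=(N_1,\dots,N_r)$ define
\[
A_N(f_1,\dots,f_k)(x)=\frac1{N_1\cdots N_r}\sum_{n_1=1}^{N_1}\cdots\sum_{n_r=1}^{N_r}\ \prod_{i=1}^k f_i\big(T_{i,1}^{P_{i,1}(n_1)}\cdots T_{i,r}^{P_{i,r}(n_r)}x\big).
\]

\begin{theorem}\label{main}
Assume that for each $j$ the polynomials $P_{1,j},\dots,P_{k,j}$ have distinct degrees. Let $1<p_1,\dots,p_k<\infty$, $\frac1p=\sum_i\frac1{p_i}\le1$, and $f_i\in L^{p_i}(X)$. Then $A_N(f_1,\dots,f_k)$ converges almost everywhere and in $L^p(X)$ as $\min_jN_j\to\infty$. Moreover,
\begin{equation}\label{maximal}
\Big\|\sup_{N_1,\dots,N_r\ge1}|A_N(f_1,\dots,f_k)|\Big\|_{p}\lesssim\prod_{i=1}^k\|f_i\|_{p_i}.
\end{equation}
\end{theorem}

The transformations may coincide or be trivial, and nothing is assumed about how the degrees in different variables compare. For instance, the theorem covers the averages over $n\le N_1$, $m\le N_2$ of
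\[
f(T^nS^mx)\,g(T^{n^2}S^{m^2}x),\qquad f(T^nS^{m^2}x)\,g(S^{n^2}T^{m}x),\qquad f(T^{n+m^2}x)\,g(T^{n^2+m}x).
\]
In the last two examples the degrees are ordered in opposite ways in $n$ and $m$, so neither iterate dominates the other on all rectangles. We do not treat equal degrees in the same variable or mixed monomials such as $nm$.

The proof gives a formula for the limit in terms of rational eigenfunctions; see \eqref{limit}. It has the following consequence.

\begin{corollary}\label{cor}
Suppose in addition that $\mu(X)=1$ and that for each $i$ the $\Z^r$-action generated by $T_{i,1},\dots,T_{i,r}$ is totally ergodic. Then the limit equals $\prod_i\int f_i\,d\mu$ almost everywhere.
\end{corollary}

Since $A_N$ is not a composition of one-parameter averages, Theorem \ref{main} cannot be obtained by iterating the result for \eqref{onepar}. We instead reduce it to vector-valued estimates for one-parameter operators. Reductions of this type are used for multi-parameter multipliers by Benea and Muscalu \cite{BM}, and for fiber-wise multipliers by Bernicot and Durcik \cite{BD}. Here the estimates are $\ell^\infty$-valued, and they must retain the power saving in the multilinear Weyl inequality of \cite{KMPWW} under a supremum over infinitely many scales in all the other parameters.

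The main new step is Lemma \ref{majorant}. It shows that on short pieces of a fiber, a multi-parameter family of averages of $g$ is majorized by a single random function, whose norm is not much larger than that of $g$. To prove it, we apply the noncommutative maximal inequality of Junge and Xu \cite{JX} to rank-one matrices built from $g$. That inequality can be iterated in the number of parameters. It replaces the metric entropy argument of \cite{B1,KMT}, which uses the linear order of the scales.

Section \ref{sec:prelim} states the three results that we import. Section \ref{sec:max} passes from single-scale bounds to maximal bounds. Section \ref{sec:one} carries out the circle method in one parameter, and Section \ref{sec:end} combines the parameters.

\medskip
\noindent{\bf Notation.} We write $e(t)=e^{2\pi it}$ and $[N]=\{1,\dots,N\}$, and $\E$ denotes an average or an expectation. The constants $c,C>0$ and those implicit in $\lesssim$ may depend on $k$, $r$, the polynomials and the exponents. The symbol $D_l$ denotes a quantity that is $O_\varepsilon(2^{\varepsilon l})$ for every $\varepsilon>0$. Like $c$ and $C$, it may change from line to line.

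\section{Preliminaries}\label{sec:prelim}

\subsection{Kernels and exponents}
Let $\Gamma$ be a lattice $\Z^n$. We identify a kernel $w\in\ell^1(\Gamma)$ with the operator $wg(x)=\sum_vw(v)g(x+v)$, whose symbol is $\widehat w(\xi)=\sum_vw(v)e(v\cdot\xi)$. For $\kappa\in\ell^1(\Z^m)$, $m\le k$, and linearly independent $\gamma_1,\dots,\gamma_m\in\Gamma$, set
\[
\kappa^\gamma[g_1,\dots,g_m](x)=\sum_{v\in\Z^m}\kappa(v)\prod_{i=1}^m g_i(x+v_i\gamma_i).
\]
We omit $\gamma$ when it is the standard basis of $\Z^m$. For $\bp=(p_1,\dots,p_m)$ and $1/p=\sum_i1/p_i\le1$, let $\|\kappa\|_\bp$ be the norm of $\kappa[\,\cdot\,]$ from $\ell^{p_1}\times\dots\times\ell^{p_m}$ to $\ell^p$. Clearly $\|\kappa\|_\bp\le\|\kappa\|_{\ell^1}$. Restricting to cosets of $\sum_i\Z\gamma_i$ and using H\"older's inequality, we see that $\kappa^\gamma$ has norm at most $\|\kappa\|_\bp$.

Fix an integer $p_0\ge4k$. An exponent $q$ is \emph{allowed} if $1/p_0\le1/q\le1-1/p_0$. A tuple $\bp$ is \emph{allowed} if its entries are allowed and $\sum_i1/p_i\le1$. It is \emph{inner} if, in addition, $2/p_0\le1/p_i\le1-2/p_0$ for all $i$. We take $p_0$ so large that the tuple in Theorem \ref{main} is inner. The tuple $\bk=(k,\dots,k)$, of any length $m\le k$, is also inner.

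We will interpolate in the following form.
\begin{itemize}
\item[(I)] Suppose that a supremum of absolute values of multilinear operators has norm at most $B$ at all allowed tuples, and at most $\delta B$ at one allowed tuple $\mathbf q$ with $\sum_i1/q_i=1$. Then it has norm at most $\delta^{1/p_0}B$ at all inner tuples.
\end{itemize}
Indeed, if $\bp$ is inner and $\vartheta=1/p_0$, then $1/p_i=\vartheta/q_i+(1-\vartheta)/\tilde q_i$ defines an allowed tuple $\tilde{\mathbf q}$. One linearizes the supremum and applies the multilinear Riesz--Thorin theorem.

\subsection{Three known inequalities}
The first is the multilinear Weyl inequality.

\begin{known}[{\cite[Theorem 6.1]{KMPWW}}]\label{weyl}
Let $P_1,\dots,P_m\in\Z[n]$ have distinct degrees $d_i\ge1$, and let $\alpha_N=\E_{n\in[N]}\delta_{(P_1(n),\dots,P_m(n))}$. Let $1<p_i<\infty$ and $1/p=\sum_i1/p_i\le1$. There is $c>0$ such that for $N\ge L\ge1$ and $g_1,\dots,g_m\in\ell^1(\Z^m)$,
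\[
\|\alpha_N[g_1,\dots,g_m]\|_p\lesssim L^{-c}\prod_i\|g_i\|_{p_i},
\]
provided that for some $i$ the Fourier transform of $g_i$ in the $i$-th variable vanishes within distance $LN^{-d_i}$ of every fraction with denominator at most $L$.
\end{known}

We apply this only to bound $\|\alpha_N*(w_1\otimes\dots\otimes w_m)\|_\bp$. The reciprocals of the inner tuples form a polytope, so by interpolation such bounds are uniform over inner tuples.

The second is the Ionescu--Wainger theorem for canonical fractions. Let $R_l\subset\Q/\Z$ be the set of fractions with denominator at most $2^l$, so that $|R_l|\le4^l$. For a smooth function $h$ supported near $0$, let $[h]_l$ be the kernel on $\Z$ with symbol $\sum_{\theta\in R_l}h(\xi-\theta)$. Let $\|h\|_{\mathcal M}$ be the norm of $h$ as a Fourier multiplier on $L^{2p_0}(\R)$.

\begin{known}[{\cite[Theorem 3.3]{KMPWW}}]\label{iw}
There is $C_0\ge4$, depending on $p_0$, such that if $l\ge1$ and $h$ is supported in $[-2^{-C_0l},2^{-C_0l}]$, then $[h]_l$ has norm at most $D_l\|h\|_{\mathcal M}$ on $\ell^q(\Z)$ for all allowed $q$.
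\end{known}

Since $C_0\ge4$, the translates of $h$ here have disjoint supports.

For the third inequality, write $E_{\gamma,n}g(x)=\E_{|v|\le n}\,g(x+v\gamma)$ for $\gamma\in\Gamma$ and $n\ge0$. If $W$ is a function on $\Gamma$ with values in the positive semidefinite matrices of a fixed size, put $\|W\|_s=(\sum_x\Tr W(x)^s)^{1/s}$.

\begin{known}[{\cite[Theorem 4.1]{JX}}]\label{jx}
Let $1<s<\infty$, $\gamma\in\Gamma$ and $\|W\|_s<\infty$. There is a positive semidefinite matrix function $A$ such that $E_{\gamma,n}W(x)\le A(x)$ for all $n$ and $x$, and $\|A\|_s\le C_s\|W\|_s$. The constant $C_s$ depends only on $s$.
\end{known}

This is the noncommutative Dunford--Schwartz maximal inequality, applied to the translations by $\gamma$ and $-\gamma$ on the algebra of bounded matrix functions on $\Gamma$.

\section{A maximal estimate for fiber-wise operators}\label{sec:max}

Families of kernels in this section and the next have finite index sets. No constant depends on the size of these sets, so the resulting maximal estimates extend to infinitely many scales by monotone convergence.

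\subsection{Dominated and split families}
A family $(\Psi_M)\subset\ell^1(\Gamma)$ is \emph{$D$-dominated}, of order $b$, if for all $g$ and $M$ we have pointwise
\begin{equation}\label{dom}
|\Psi_Mg|\le E_M\big(\E_\omega|V_\omega g|\big).
\end{equation}
Here $V_\omega$ is a random kernel, independent of $M$, whose operator norm on $\ell^q$ is at most $D$ for all allowed $q$. Each $E_M$ is a countable convex combination of products $E_{\gamma_1,n_1}\cdots E_{\gamma_b,n_b}$, where $\gamma_1,\dots,\gamma_b\in\Gamma$ are independent of $M$. All orders that occur are $O(r)$. Implicit constants may depend on the order, and we will not keep track of it. We record four properties.
\begin{itemize}
\item[(D1)] $\|\sup_M|\Psi_Mg|\|_q\lesssim D\|g\|_q$ for allowed $q$.
\item[(D2)] If $(\Psi'_{M'})$ is $D'$-dominated, then $(\Psi_M\Psi'_{M'})$ is $DD'$-dominated. The sum and the union of the two families are $4(D+D')$-dominated.
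\item[(D3)] Domination is preserved if all kernels are multiplied by one character of $\Gamma$, or if a family on $\Z$ is made to act along a nonzero vector of $\Gamma$.
\item[(D4)] A family on $\Z$ with $|\Psi_M(v)|\le\rho_M(1+\rho_M|v|)^{-2}$, $0<\rho_M\le1$, is $O(1)$-dominated.
\end{itemize}
Property (D1) follows by iterating the Hardy--Littlewood inequality. The product rule holds because all the operators commute, so that
\[
|\Psi_M\Psi'_{M'}g|\le E_ME'_{M'}\E_{\omega,\omega'}|V_\omega V'_{\omega'}g|.
\]
For sums and unions, use $(E_M+E'_{M'})/2$ and choose between $4V_\omega$ and $4V'_{\omega'}$ with equal probability. For (D3), apply the same operation to $V_\omega$. For (D4), write the majorant as a superposition of symmetric averages.

A family $(\kappa_N)\subset\ell^1(\Z^m)$ is \emph{$D$-split} if
\[
\kappa_N=\int\Psi^z_{1,N}\otimes\dots\otimes\Psi^z_{m,N}\,d\pi(z),
\]
where $\pi$ is a complex measure of total variation at most $D$, independent of $N$, and each family $(\Psi^z_{i,N})_N$ is $1$-dominated on $\Z$. The constants $D$ add under sums of families. If $\sum_N\|\kappa_N\|_{\ell^1}\le D$, then $(\kappa_N)$ is $D$-split, as one sees by expanding it into point masses.

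Finally, let $\|(\kappa_N)\|^*_\bp$ be the least constant $B$ such that
\[
\Big\|\sup_{N,M}\big|\kappa_N^\gamma[\Psi_{1,M}g_1,\dots,\Psi_{m,M}g_m]\big|\Big\|_p\le B\prod_i\|g_i\|_{p_i}
\]
for all $\Gamma$, all linearly independent $\gamma_i$, and all $1$-dominated families $(\Psi_{i,M})_M$ of order at most $b$. Every estimate for this norm is asserted for each fixed $b$, with decay exponents independent of $b$. By (D1) and H\"older's inequality,
\begin{equation}\label{splitbound}
\|(\kappa_N)\|^*_\bp\lesssim D\quad\text{if $(\kappa_N)$ is $D$-split and $\bp$ is allowed.}
\end{equation}
By (D3), the norm is unchanged if $\kappa_N(v)$ is multiplied by $e(\theta\cdot v)$ with $\theta$ fixed.

\subsection{A random majorant}

\begin{lemma}\label{majorant}
Let $(\Psi_M)$ be $1$-dominated on $\Gamma$, let $0\ne\gamma\in\Gamma$, let $K\ge1$ be an integer, and let $2<q\le3$. For every $g\in\ell^q(\Gamma)$ there is a random function $G$ on $\Gamma$ with
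\[
\E\|G\|_q\lesssim_q K^{\frac12-\frac1q}\|g\|_q,
\]
such that for all $x\in\Gamma$ and all complex numbers $a_v$,
\[
\sup_M\Big|\sum_{|v|\le K}a_v\Psi_Mg(x+v\gamma)\Big|\lesssim\E\Big|\sum_{|v|\le K}a_vG(x+v\gamma)\Big|.
\]
\end{lemma}

\begin{proof}
Put $n=4K$ and consider the column vector $\mathbf g(y)=(g(y+u\gamma))_{0\le u<n}$. With $V_\omega$ as in \eqref{dom}, let
\[
W=\E_\omega(V_\omega\mathbf g)(V_\omega\mathbf g)^*.
\]
The only nonzero eigenvalue of a matrix $zz^*$ is $|z|^2$, so the triangle inequality gives $\|W\|_{q/2}\le n\|g\|_q^2$. We apply Theorem \ref{jx} successively in each of the directions that occur in the operators $E_M$. Since averaging preserves the matrix order, we obtain $A$ with
\[
E_MW\le A\ \text{ for all }M,\qquad \sum_y\Tr A(y)^{q/2}\lesssim_q n^{q/2}\|g\|_q^q.
\]
For $h\in\C^n$, apply \eqref{dom} to the scalar function $h^*\mathbf g$ and use the Cauchy--Schwarz inequality. This yields, for all $h$, $y$ and $M$,
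\begin{equation}\label{ellipsoid}
|h^*\Psi_M\mathbf g(y)|^2\le h^*(E_MW)(y)\,h\le h^*A(y)h.
\end{equation}

Fix a base point on each coset of $\Z\gamma$ and choose an offset uniformly from $\{0,\dots,n-1\}$. This cuts each coset into blocks $\{y+u\gamma:0\le u<n\}$, and every $y\in\Gamma$ starts a block with probability $1/n$. Let $\zeta$ be an independent standard Gaussian vector in $\C^n$. On the block starting at $y$, define $(G(y+u\gamma))_u=A(y)^{1/2}\zeta$. By convexity, $\sum_uA(y)_{uu}^{q/2}\le\Tr A(y)^{q/2}$. Hence
\[
\E\|G\|_q^q\lesssim\frac1n\sum_y\sum_uA(y)_{uu}^{q/2}\lesssim_q n^{q/2-1}\|g\|_q^q.
\]

With probability $1/2$ the points $x+v\gamma$, $|v|\le K$, lie in a single block, say the one starting at $y$. Given such an offset, there is $h\in\C^n$ such that
\[
\sum_va_v\Psi_Mg(x+v\gamma)=h^*\Psi_M\mathbf g(y),\qquad \sum_va_vG(x+v\gamma)=h^*A(y)^{1/2}\zeta.
\]
The second sum is a centered Gaussian with variance $h^*A(y)h$, so the claim follows from \eqref{ellipsoid}.
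\end{proof}

\subsection{From single-scale bounds to maximal bounds}

\begin{proposition}\label{stable}
For every $c_0>0$ there is $c=c(c_0,k,p_0)>0$ with the following property. Let $K\ge1$ and $m\le k$. Suppose that the single kernel $\beta\in\ell^1(\Z^m)$ is $D$-split, that $\sum_v|v||\beta(v)|\le DK$, and that $\|\beta\|_\bp\le DK^{-c_0}$ for all inner $\bp$. Then $\|\beta\|^*_\bp\lesssim DK^{-c}$ for all inner $\bp$.
\end{proposition}

\begin{proof}
We may assume that $D=1$ and $c_0\le1$. If $m=1$, we commute $\beta$ with $\Psi_{1,M}$ and apply (D1). Let $m\ge2$, and for $0\le i\le m$ set
\[
S_i(g_1,\dots,g_m)=\sup_{M_1,\dots,M_i}\big|\beta^\gamma[\Psi_{1,M_1}g_1,\dots,\Psi_{i,M_i}g_i,g_{i+1},\dots,g_m]\big|.
\]
By \eqref{splitbound}, each $S_i$ has norm $O(1)$ at all allowed tuples. We show by induction that its norm at inner tuples is $O(K^{-\epsilon_i})$, where $\epsilon_i=c_0(2p_0)^{-i}$. For $i=0$ this is the hypothesis.

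Let $i\ge1$. Choose $q\in(2,3]$ with $1-2/q\le\epsilon_{i-1}/2$. Let $\mathbf q$ have $i$-th entry $q$ and all other entries equal, with reciprocals summing to $1$. This tuple is inner because $p_0\ge4k$.

Let $S_i'$ and $S_{i-1}'$ be defined using the restriction of $\beta$ to $|v|\le K^2$. The discarded part has $\ell^1$ norm at most $1/K$, so this changes the operator norms by $O(1/K)$. Fix $x$, the indices $M_1,\dots,M_{i-1}$, and all functions except the $i$-th. The expression defining $S_i'$ is then a linear combination of the values $\Psi_{i,M_i}g_i(x+v\gamma_i)$, $|v|\le K^2$, with coefficients independent of $M_i$. Lemma \ref{majorant} therefore gives the pointwise bound
\[
S_i'(g_1,\dots,g_m)\lesssim\E\,S_{i-1}'(g_1,\dots,g_{i-1},G,g_{i+1},\dots,g_m),
\]
where $\E\|G\|_q\lesssim K^{1-2/q}\|g_i\|_q$. By the induction hypothesis, $S_i$ has norm $O(K^{-\epsilon_{i-1}/2})$ at $\mathbf q$. Now (I) completes the induction.
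\end{proof}

\section{The one-parameter kernels}\label{sec:one}

In this section we fix $P=(P_1,\dots,P_k)$ with distinct degrees $d_i\ge1$. Let $P_i^*$ be the leading monomial of $P_i$, let $d=\max_id_i$, and let $\alpha_N=\E_{n\in[N]}\delta_{P(n)}$. We also fix an integer $a\ge1$, on which constants may depend. The scale $N$ always belongs to
\[
\D(a)=\{a2^n:n\ge0\}.
\]

Let $\eta$ be smooth and even, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. For $0<\rho\le1/4$ and $y\in\R$, put $\varphi_{\rho,y}(\xi)=e(y\xi)\eta(\xi/\rho)$. This is the symbol of the kernel $w_{\rho,y}(v)=\rho\check\eta(\rho(v-y))$ on $\Z$, and
\begin{equation}\label{wpoint}
|w_{\rho,y}(v)|+\rho^{-1}|\partial_yw_{\rho,y}(v)|\lesssim\rho(1+\rho|v-y|)^{-3}.
\end{equation}
In particular,
\begin{equation}\label{wnorm}
\|w_{\rho,y}\|_{\ell^1}\lesssim1,\quad \|w_{\rho,y}-w_{\rho,y'}\|_{\ell^1}\lesssim\rho|y-y'|,\quad\sum_v|v||w_{\rho,y}(v)|\lesssim|y|+\rho^{-1}.
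\end{equation}
For $\theta\in(\Q/\Z)^k$, let $\sigma(\theta)$ be the mean of the periodic sequence $e(\theta\cdot P(n))$. The major arc approximations to $\alpha_N$ are built from
\[
\tau^s_N=\int_0^1\bigotimes_{i=1}^kw_{2^sN^{-d_i},\,P_i^*(Nt)}\,dt,\qquad
\nu_N^{l,s}(v)=\sum_{\theta\in R_l^k}\sigma(\theta)e(-\theta\cdot v)\,\tau_N^s(v).
\]

\begin{proposition}\label{approx}
There are integers $\lambda,\Lambda\ge1$ such that for all $l\ge1$ the kernels
\[
\kappa_N^l=\begin{cases}\alpha_N,&N\le2^{\Lambda l},\\ \nu_N^{l,\lambda l},&N>2^{\Lambda l},\end{cases}
\]
form a $D_l$-split family and satisfy $\|(\kappa_N^{l+1}-\kappa_N^l)_N\|^*_\bk\lesssim2^{-cl}$.
\end{proposition}

We deduce this from three lemmas. As in \cite{KMT,KMPWW}, the decay in the denominators and the decay in the distance to the fractions are treated separately.

\subsection{The major arc kernels}
Put $C_1=C_0+3k+1$. For $\rho\le2^{-C_0l-1}$, let $\beta_{l,\rho}$ be the kernel on $\Z^k$ with symbol
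\[
\sum_{\theta\in R_l^k}\sigma(\theta)\prod_{i=1}^k\eta\big((\xi_i-\theta_i)/\rho\big).
\]

\begin{lemma}\label{major}
Let $s\ge l\ge1$, and let $N$ range over the scales with $N\ge2^{s+C_1l}$.
\begin{itemize}
\item[(a)] $\|\alpha_N-\nu_N^{l,s}\|_\bp\lesssim2^{-cl}$ for all inner $\bp$.
\item[(b)] For each $i$ and $t\in[0,1]$, the kernels $\Psi_{i,N}^{l,s,t}=[\varphi_{2^sN^{-d_i},P_i^*(Nt)}]_l$ form an $sD_l$-dominated family.
\item[(c)] The kernel $\beta_{l,\rho}$ is $D_l$-split, and $(\nu_N^{l,s})_N$ is $s^kD_l$-split.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\rho_i=2^sN^{-d_i}$ and $\Pi_i=[\varphi_{\rho_i,0}]_l$. The symbol of $I-\Pi_i$ vanishes on the arcs of Theorem \ref{weyl} with $L=2^l$. Inserting the $\Pi_i$ one at a time and using Theorems \ref{weyl} and \ref{iw}, we get $\|\alpha_N-\alpha_N*\bigotimes_i\Pi_i\|_\bp\le2^{-cl}D_l$. Next,
\[
\Big(\alpha_N*\bigotimes_i\Pi_i\Big)(v)=\sum_{\theta\in R_l^k}e(-\theta\cdot v)\,\E_{n\in[N]}e(\theta\cdot P(n))\prod_iw_{\rho_i,P_i(n)}(v_i).
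\]
Each $\theta$ has a common denominator $Q\le2^{kl}$. Cut $(0,N]$ into intervals of length $Q$ and a shorter remainder. If $n$ and $u$ lie in the same interval, then $|P_i(n)-P_i^*(u)|\lesssim QN^{d_i-1}$. By \eqref{wnorm}, the average over $n$ differs from $\sigma(\theta)\tau_N^s$ by $O(Q2^s/N)$ in $\ell^1$. The total error is $O(2^{3kl+s}/N)=O(2^{-l})$.

(b) This combines the logarithmic bound for shifted square functions, used in \cite{KMT}, with the usual division into small and large scales \cite{MT,MSW}. Write $\rho_N=N^{-d_i}$ and $\Phi_N=[\varphi_{\rho_N,0}]_l$. Then $\Psi_{i,N}^{l,s,t}-\Phi_N=[h_N]_l$, where $|h_N(\xi)|\lesssim\min(1,|\xi|/\rho_N)$ and $h_N(\xi)=0$ for $|\xi|>2^{s+1}\rho_N$. The kernel of $h_N$ on $\R$ satisfies
\[
\int_{|x|>2|z|}|\check h_N(x-z)-\check h_N(x)|\,dx\lesssim\min\big(1,\,2^s\rho_N|z|,\,(\rho_N|z|)^{-1}\big).
\]
Both bounds sum over $N$ to $O(s)$. By the Calder\'on--Zygmund theorem, $\|\sum_N\pm h_N\|_{\mathcal M}\lesssim s$ for all choices of signs. With independent random signs we have
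\[
|[h_N]_l\,g|\le\E\Big|\sum_{N'}\pm[h_{N'}]_l\,g\Big|,
\]
so Theorem \ref{iw} shows that $([h_N]_l)_N$ is $sD_l$-dominated.

It remains to treat $(\Phi_N)$. Let $Q=(2^l)!$ and $\rho=2^{-C_0l}/(8Q)$. For the scales with $2\rho_N\le\rho$ we have
\[
\Phi_N=U_N[\varphi_{\rho,0}]_l,\qquad U_N(v)=Q\,\mathbf 1_{Q\mid v}\,w_{\rho_N,0}(v),
\]
because $U_N$ has symbol $\sum_{n\in[Q]}\eta((\xi-n/Q)/\rho_N)$. By (D4), applied along $Q\Z$, the family $(U_N)$ is $O(1)$-dominated. Thus these $\Phi_N$ are $D_l$-dominated.

List the other scales as $N_0<\dots<N_J$. Then $J\lesssim l2^l$, so $J<2^u$ with $u\lesssim l$. For a dyadic interval $I=[n,n']\subset[0,J]$ with integer endpoints, let $\Delta_I=\Phi_{N_{n'}}-\Phi_{N_n}$. Every $\Phi_{N_n}-\Phi_{N_0}$ is a sum of at most $u$ such increments, and hence
\[
|(\Phi_{N_n}-\Phi_{N_0})g|\le u\,\E\Big|\sum_I\pm\Delta_Ig\Big|.
\]
Here $\sum_I\pm\Delta_I=[h]_l$, where $h$ is a combination of the functions $\eta(\xi/\rho_{N_{n+1}})-\eta(\xi/\rho_{N_n})$ with coefficients bounded by $u$. Mikhlin's theorem gives $\|h\|_{\mathcal M}\lesssim u$. Theorem \ref{iw}, which also bounds $\Phi_{N_0}$, and (D2) finish the proof of (b).

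(c) With $Q=(2^l)!$ we have $\beta_{l,\rho}=\E_{n\in[Q]}\bigotimes_iB_{i,n}$, where $B_{i,n}$ has symbol
\[
\sum_{\theta\in R_l}e(\theta P_i(n))\,\eta\big((\xi-\theta)/\rho\big)=e(\xi P_i(n))\sum_{\theta\in R_l}\varphi_{\rho,-P_i(n)}(\xi-\theta).
\]
Since $\|\varphi_{\rho,y}\|_{\mathcal M}\lesssim1$ uniformly in $\rho$ and $y$, Theorem \ref{iw} bounds the operator norm of $B_{i,n}$ by $D_l$. This proves the first claim. For $\rho=2^{-C_0l-1}$, comparison of symbols gives
\[
\nu_N^{l,s}=\int_0^1\beta_{l,\rho}*\bigotimes_i\Psi_{i,N}^{l,s,t}\,dt,
\]
and the second claim follows from (b) and (D2).
\end{proof}

\subsection{Increasing the denominators}

\begin{lemma}\label{arith}
There is $C_2$ such that for $l\ge1$ and $s\ge l+1$,
\[
\big\|(\nu_N^{l+1,s}-\nu_N^{l,s})_{N\ge2^{s+C_2l}}\big\|^*_\bk\lesssim s^k2^{-cl}.
\]
\end{lemma}

\begin{proof}
Let $N_0$ be the least scale with $N_0\ge2^{(C_1+1)(l+1)}$. Put $\rho=2^{-C_1(l+1)}N_0^{-d}$ and
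\[
\beta=\beta_{l+1,\rho}-\beta_{l,\rho},\qquad
\tilde\beta=\big(\nu_{N_0}^{l+1,l+1}-\nu_{N_0}^{l,l+1}\big)*\bigotimes_i[\varphi_{\rho,0}]_{l+1}.
\]
By Lemma \ref{major}(a) and Theorem \ref{iw}, $\|\tilde\beta\|_\bp\le2^{-cl}D_l$ for all inner $\bp$. The symbol of $\tilde\beta$ is
\[
\sum_{\theta\in R_{l+1}^k\setminus R_l^k}\sigma(\theta)\int_0^1\prod_i\varphi_{\rho,P_i^*(N_0t)}(\xi_i-\theta_i)\,dt.
\]
Replacing each $P_i^*(N_0t)$ by $0$ gives the symbol of $\beta$. So \eqref{wnorm} yields $\|\beta-\tilde\beta\|_{\ell^1}\lesssim4^{kl}\rho N_0^d\lesssim2^{-l}$, and therefore $\|\beta\|_\bp\lesssim2^{-cl}$. Also, $\beta$ is $D_l$-split and $\sum_v|v||\beta(v)|\lesssim4^{kl}/\rho\lesssim2^{Cl}$. Proposition \ref{stable} with $K=2^{Cl}$ gives $\|\beta\|_\bk^*\lesssim2^{-cl}$.

If $C_2$ is large and $N\ge2^{s+C_2l}$, then $2^{s+1}/N\le\rho$, and so
\[
\nu_N^{l+1,s}-\nu_N^{l,s}=\int_0^1\beta*\bigotimes_i\Psi_{i,N}^{l+1,s,t}\,dt.
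\]
By Lemma \ref{major}(b) and (D2), for fixed $t$ the factors depending on $N$ can be absorbed into the dominated families in the definition of $\|\beta\|^*_\bk$. This costs a factor $s^kD_l$.
\end{proof}

\subsection{Widening the arcs}

\begin{lemma}\label{real}
There are $C_3,c_1>0$ such that for $s\ge1$,
\[
\big\|(\tau_N^{s+1}-\tau_N^s)_{N\ge2^{C_3s}}\big\|_\bk^*\lesssim2^{-c_1s}.
\]
\end{lemma}

\begin{proof}
Write $\eta_n(\xi)=\eta(2^{-n}\xi)$ and $u=(2k+1)s$. We telescope the difference of the two tensor products and then split $\eta_{-u}$ off each undifferenced factor. The symbol of $\tau_N^{s+1}-\tau_N^s$ becomes a sum of $O(1)$ terms
\begin{equation}\label{term}
\int_0^1\prod_{i=1}^ke\big(\xi_iP_i^*(Nt)\big)\,\psi_i(N^{d_i}\xi_i)\,dt.
\end{equation}
Each term comes with a set $S\subset[k]$ and an index $i_0\in S$ such that
\begin{itemize}
\item $\psi_{i_0}=\eta_{s+1}-\eta_s$;
\item $\psi_i$ is $\eta_s-\eta_{-u}$ or $\eta_{s+1}-\eta_{-u}$ for $i\in S\setminus\{i_0\}$;
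\item $\psi_i=\eta_{-u}$ for $i\notin S$.
\end{itemize}

Let $N_0=a2^{u+s}$, and take $C_3$ so large that $N\ge N_0$. Then $h_i=(N/N_0)^{d_i}$ is a positive integer. In \eqref{term} we replace the shift $y=P_i^*(Nt)$ by $y'=0$ if $i\notin S$, and by $y'=h_iP_i(\lceil N_0t\rceil)$ if $i\in S$. In the latter case $|y-y'|\lesssim N^{d_i}/N_0$. The kernel of each factor is some $w_{\rho,y}$, or a difference of two of these, and in every case $\rho|y|\lesssim2^s$ and $\rho|y-y'|\lesssim2^{-u}$. By \eqref{wpoint}, the error is a sum of $O(1)$ kernels, each bounded by
\[
C\,2^{2ks-u}\prod_i\rho_i(1+\rho_i|v_i|)^{-2}
\]
with some $\rho_i=\rho_i(N)\le1$. By the Hardy--Littlewood inequality and (D1), it contributes $O(2^{-s})$.

After the replacement, the symbol is
\[
\E_{n\in[N_0]}\,e\Big(\sum_{i\in S}h_i\xi_iP_i(n)\Big)\prod_{i=1}^k\psi_i(N^{d_i}\xi_i).
\]
Let $\chi$ be the $1$-periodic function equal to $(\eta_{s+2}-\eta_{s-1})(N_0^{d_{i_0}}\xi)$ for $|\xi|\le1/2$. We may insert the factor $\chi(h_{i_0}\xi_{i_0})$, since it equals $1$ on the support of $\psi_{i_0}(N^{d_{i_0}}\xi_{i_0})$. So let $\beta\in\ell^1(\Z^S)$ have symbol
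\[
\chi(\xi_{i_0})\,\E_{n\in[N_0]}\,e\Big(\sum_{i\in S}\xi_iP_i(n)\Big).
\]
On $[-1/2,1/2]$, the function $\chi$ vanishes unless $2^{s-1}<N_0^{d_{i_0}}|\xi|<2^{s+3}$. As $N_0\ge2^{6s}$, it vanishes on all the arcs of Theorem \ref{weyl} with $L=2^{s-1}$. Hence $\|\beta\|_\bp\lesssim2^{-cs}$ for inner $\bp$. Moreover, $\|\beta\|_{\ell^1}\lesssim1$ and $\sum_v|v||\beta(v)|\lesssim N_0^d$. Proposition \ref{stable} gives $\|\beta\|^*_\bk\lesssim2^{-cs}$.

Now let $\gamma_i$, $\Psi_{i,M}$, $g_i$ be as in the definition of $\|\cdot\|^*_\bk$. Let $g_{i,N}$ be obtained by applying the multiplier $\psi_i(N^{d_i}\,\cdot)$ to $g_i$ along $\gamma_i$. The maximal function that we need to estimate is at most
\[
\sup_NF_N\cdot\prod_{i\notin S}\sup_{N,M}|\Psi_{i,M}g_{i,N}|,\qquad F_N=\sup_M\big|\beta^{(h_i\gamma_i)_{i\in S}}[(\Psi_{i,M}g_{i,N})_{i\in S}]\big|.
\]
The factors with $i\notin S$ are bounded on $\ell^k$ by (D1), (D2) and (D4). For $i\in S$, the supports of the functions $\psi_i(N^{d_i}\,\cdot)$ have overlap $O(s)$. Interpolating Plancherel's theorem with the trivial $\ell^\infty$ bound, we get $\sum_N\|g_{i,N}\|_k^k\lesssim s\|g_i\|_k^k$. With $m=|S|$, H\"older's inequality in $N$ gives
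\[
\sum_N\|F_N\|_{k/m}^{k/m}\lesssim2^{-csk/m}\sum_N\prod_{i\in S}\|g_{i,N}\|_k^{k/m}\lesssim s\,2^{-csk/m}\prod_{i\in S}\|g_i\|_k^{k/m}.
\]
This bounds $\|\sup_NF_N\|_{k/m}$, and one more application of H\"older's inequality proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{approx}}
Choose $\lambda$ with $c_1\lambda\ge2k+1$, and then $\Lambda\ge\max(\lambda+C_1,\lambda+C_2,\lambda C_3)$. There are $O(l)$ scales $N\le2^{\Lambda l}$, and $\|\alpha_N\|_{\ell^1}=1$. Together with Lemma \ref{major}(c), this shows that $(\kappa_N^l)_N$ is $D_l$-split.

The difference $\kappa_N^{l+1}-\kappa_N^l$ vanishes for $N\le2^{\Lambda l}$. For each of the at most $\Lambda$ scales in $(2^{\Lambda l},2^{\Lambda(l+1)}]$ it equals $\beta=\alpha_N-\nu_N^{l,\lambda l}$. By Lemma \ref{major}, this kernel is $D_l$-split and $\|\beta\|_\bp\lesssim2^{-cl}$ for inner $\bp$. By \eqref{wnorm}, $\sum_v|v||\beta(v)|\lesssim4^{kl}N^d\lesssim2^{Cl}$. So Proposition \ref{stable} gives the required bound for these scales.

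For $N>2^{\Lambda(l+1)}$, the difference equals
\[
\big(\nu_N^{l+1,\lambda(l+1)}-\nu_N^{l,\lambda(l+1)}\big)(v)+\sum_{s=\lambda l}^{\lambda(l+1)-1}\sum_{\theta\in R_l^k}\sigma(\theta)e(-\theta\cdot v)\,(\tau_N^{s+1}-\tau_N^s)(v).
\]
Lemma \ref{arith} bounds the first term. By Lemma \ref{real} and the invariance of $\|\cdot\|^*_\bk$ under modulation, the second contributes $O(4^{kl}2^{-c_1\lambda l})=O(2^{-l})$. \qed

\section{The multi-parameter averages}\label{sec:end}

Fix positive integers $a_1,\dots,a_r$ and put $\D=\D(a_1)\times\dots\times\D(a_r)$. Let $\kappa^l_{j,N_j}$, $\sigma_j$ and $\lambda_j$ be the objects of Section \ref{sec:one} for the polynomials $P_{1,j},\dots,P_{k,j}$. For $N\in\D$ and $f=(f_1,\dots,f_k)$, define
\[
A_N^l(f)(x)=\sum_{v\in\Z^{k\times r}}\ \prod_{j=1}^r\kappa^l_{j,N_j}(v_{1,j},\dots,v_{k,j})\prod_{i=1}^kf_i\big(T_{i,1}^{v_{i,1}}\cdots T_{i,r}^{v_{i,r}}x\big).
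\]
For fixed $N$ we have $A_N^l=A_N$ once $l$ is large.

\subsection{The maximal estimate}
Let $\bp$ be as in Theorem \ref{main}. We claim that
\begin{align}
\Big\|\sup_{N\in\D}|A_N^l(f)|\Big\|_p&\le D_l\prod_i\|f_i\|_{p_i},\label{tame}\\
\Big\|\sup_{N\in\D}|A_N^{l+1}(f)-A_N^l(f)|\Big\|_p&\lesssim2^{-cl}\prod_i\|f_i\|_{p_i}.\label{decay}
\end{align}
We may restrict to finitely many scales, and the kernels are summable. So by Calder\'on's transference principle \cite{Cal}, in the multilinear form used in \cite[Proposition 3.2]{KMT}, it suffices to take $X=\Z^{k\times r}$ and to let $T_{i,j}$ be the translation by the basis vector $e_{i,j}$.

Insert the split representation of $(\kappa^l_{j,N_j})$ for every $j$. For fixed values of the integration variables, the operator is a pointwise product of $k$ functions. The $i$-th one is obtained from $f_i$ by applying dominated families along $e_{i,1},\dots,e_{i,r}$. By (D1)--(D3), estimate \eqref{tame} holds, in fact at all allowed tuples.

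Next, $A_N^{l+1}-A_N^l$ is a sum of $r$ terms. In the $j$-th term, the $j$-th kernel is $\kappa^{l+1}_{j,N_j}-\kappa^l_{j,N_j}$ and the other kernels have level $l$ or $l+1$. Insert the split representations of those other kernels. The term becomes an integral, against a measure of total variation at most $D_l$, of operators
\[
(\kappa^{l+1}_{j,N_j}-\kappa^l_{j,N_j})^\gamma[\Psi_{1,M}f_1,\dots,\Psi_{k,M}f_k],\qquad\gamma=(e_{1,j},\dots,e_{k,j}).
\]
Here $M=(N_{j'})_{j'\ne j}$, and each family $(\Psi_{i,M})_M$ is $1$-dominated by (D2). Proposition \ref{approx} gives \eqref{decay} at the tuple $\bk$. By \eqref{tame} and (I), it holds at $\bp$ as well.

Summing \eqref{decay} over the levels, we find that
\begin{equation}\label{tail}
H_l:=\sup_{N\in\D}|A_N(f)-A_N^l(f)|\quad\text{satisfies}\quad\|H_l\|_p\lesssim2^{-cl}\prod_i\|f_i\|_{p_i}.
\end{equation}
Take $l=1$ and all $a_j=1$. Then \eqref{tame} and \eqref{tail} bound the supremum over dyadic rectangles. This implies \eqref{maximal}, since for nonnegative functions an arbitrary average is at most $2^r$ times a dyadic one.

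\subsection{Convergence at a fixed level}
For $\theta\in(\Q/\Z)^{k\times r}$, let $f_{i,\theta}$ be the mean ergodic projection of $f_i$ onto the space of $g\in L^{p_i}$ with $g\circ T_{i,j}=e(\theta_{i,j})g$ for all $j$. We claim that for fixed $l$, as $\min_jN_j\to\infty$ in $\D$, the functions $A_N^l(f)$ converge almost everywhere to
\begin{equation}\label{limit}
F^l=\sum_{\theta\in R_l^{k\times r}}\ \prod_{j=1}^r\sigma_j(\theta_{1,j},\dots,\theta_{k,j})\prod_{i=1}^kf_{i,\theta}.
\end{equation}
When all $N_j$ are large, $A_N^l(f)$ is given by the same sum with $\prod_if_{i,\theta}$ replaced by $\int_{[0,1]^r}\prod_iB^{i,\theta}_{N,t}f_i\,dt$. Here
\[
B^{i,\theta}_{N,t}g=\sum_{v\in\Z^r}w_1(v_1)\cdots w_r(v_r)\,U_1^{v_1}\cdots U_r^{v_r}g,\qquad U_jg=e(-\theta_{i,j})\,g\circ T_{i,j},
\]
and $w_j=w_{\rho,y}$ with $\rho=2^{\lambda_jl}N_j^{-\deg P_{i,j}}$ and $y=P_{i,j}^*(N_jt_j)$. So it suffices to show that $\sup_t|B^{i,\theta}_{N,t}f_i-f_{i,\theta}|\to0$ almost everywhere.

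Since $l$ is fixed, $\rho|y|$ is bounded. By \eqref{wpoint}, $\sup_{N,t}|B^{i,\theta}_{N,t}g|$ is then bounded by a multiple of the iterated ergodic maximal function of $|g|$. It is therefore enough to check the convergence on a dense subspace of $L^{p_i}$. By the mean ergodic theorem, such a subspace is spanned by the functions fixed by all $U_j$ and the functions $(I-U_j)h$ with $h\in L^{p_i}\cap L^\infty$. The former are reproduced exactly, because $\sum_vw_j(v)=1$. The latter have projection zero, and \eqref{wnorm} gives
\[
\|B^{i,\theta}_{N,t}(I-U_j)h\|_\infty\lesssim_l N_j^{-1}\|h\|_\infty.
\]
This proves the claim.

\subsection{Completing the proofs of Theorem \ref{main} and Corollary \ref{cor}}
By \eqref{tail}, $H_l\to0$ almost everywhere. By the previous subsection, almost everywhere we also have
\[
|F^l-F^{l'}|\le H_l+H_{l'},\qquad\limsup_{N\in\D,\ \min_jN_j\to\infty}|A_N(f)-F^l|\le H_l.
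\]
Thus $F=\lim_lF^l$ exists almost everywhere, and $A_N(f)\to F$ along $\D$. Formula \eqref{limit} shows that $F$ does not depend on $a_1,\dots,a_r$.

To pass to all rectangles, we may assume by multilinearity that $f_i\ge0$. Fix an integer $J\ge1$. Every integer $N_j\ge J$ lies between $N_j^-=a2^n$ and $N_j^+=(a+1)2^n$ for some $n\ge0$ and $J\le a<2J$. Consequently,
\[
(1+1/J)^{-r}A_{N^-}(f)\le A_N(f)\le(1+1/J)^rA_{N^+}(f).
\]
The points $N^\pm$ lie in finitely many grids $\D$, and along each of them the limit is $F$. Letting $\min_jN_j\to\infty$ and then $J\to\infty$, we conclude that $A_N(f)\to F$ almost everywhere. Convergence in $L^p$ follows from \eqref{maximal} and dominated convergence. This proves Theorem \ref{main}.

Under the hypotheses of Corollary \ref{cor}, $f_{i,\theta}=0$ unless $\theta_{i,1}=\dots=\theta_{i,r}=0$, in which case $f_{i,\theta}=\int f_i\,d\mu$. Since $\sigma_j(0)=1$, we get $F^l=\prod_i\int f_i\,d\mu$ for every $l$. \qed

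\end{document}
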